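\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\OO{{\mathcal O}}
\def\PP{{\mathcal P}}
\def\WW{{\mathcal W}}
\def\XX{{\mathcal X}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Quasi-ergodicity of perturbations of the BO equation]{On the quasi-ergodicity of generic analytic perturbations of the Benjamin--Ono equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37K55 primary, 37K10, 37C20 secondary}
\keywords{Benjamin--Ono equation, Birkhoff coordinates, quasi-ergodic hypothesis, closing lemma}

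\begin{abstract}
Every solution of the Benjamin--Ono equation on the torus stays on a compact invariant torus. We prove that a Baire generic small real analytic Hamiltonian perturbation of this equation satisfies instead the quasi-ergodic hypothesis: on each energy surface in a given range, the generic solution is dense for the norm of the energy space. We also prove that time periodic solutions are generically dense. The main step is a connecting lemma in the analytic category. It uses a large number of weakly excited Birkhoff modes as a clock, whose almost orthogonal states can be told apart by entire functions of controlled size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Introduction}

We study Hamiltonian perturbations of the Benjamin--Ono (BO) equation,
\begin{equation}\label{BO}
\partial_t u = H\partial_x^2u-\partial_x(u^2)+c\,\partial_xu+\partial_x\nabla P(u)\,,\qquad x\in\T:=\R/2\pi\Z\,.
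\end{equation}
Here $u$ is real with mean zero, $H$ is the Hilbert transform and $\nabla$ is the $L^2$-gradient. The constant $c\ge0$ is arbitrary. For $P=0$, \eqref{BO} is the usual BO equation for $u-c/2$. Writing $X_F:=\partial_x\nabla F$, equation \eqref{BO} reads $\partial_tu=X_{\HH+P}(u)$, where
$$
\HH(u):=\frac1{2\pi}\int_0^{2\pi}\Big[\frac12(|\partial_x|^{1/2}u)^2+\frac c2u^2-\frac13u^3\Big]dx\,.
$$

G\'erard and Kappeler \cite{GK} constructed global Birkhoff coordinates for the case $P=0$. Thus the phase space is a union of compact invariant tori and all solutions are almost periodic. We ask what the global dynamics is for a typical small $P$. Two classical conjectures of Hamiltonian mechanics propose an answer. The \emph{quasi-ergodic hypothesis} of the Ehrenfests, Fermi and Birkhoff predicts an orbit which is dense in its energy surface, and Poincar\'e's conjecture predicts that periodic orbits are dense. We prove both for \eqref{BO}, in the real analytic category.

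Some notation is needed for the statements. Let $H^s_{r,0}$ and $H^s_{c,0}$ be the Sobolev spaces of real and of complex functions of mean zero. Denote by $\|\cdot\|$ the norm of the energy space $H^{1/2}$, and by $\tau_y$ the translation $u\mapsto u(\cdot+y)$. Fix
$$
0<E_1<E_2<E_3<(1+c)^2/4\,,
$$
and let $\OO\subset H^{1/2}_{r,0}$ be the connected component of $\{\HH<E_3\}$ containing $0$. This potential well is bounded, and it contains any given ball if $c$ and $E_3$ are large. Fix $R$ so that $\OO\subset\{\|u\|<R-1\}$. For small $r>0$, set
$$
\WW:=\{u\in H^{1/2}_{c,0}:\ \|{\rm Re}\,u\|<R,\ \|{\rm Im}\,u\|<r\}\,,\qquad
\|P\|_\WW:=\sup_{u\in\WW}\|X_P(u)\|\,.
$$
All perturbations are holomorphic on $\WW$, real for real $u$, and normalized by $P(0)=0$. We use two Banach spaces of them.

The first one, $\PP_0$, is the closure for $\|\cdot\|_\WW$ of the polynomials in finitely many Fourier coefficients $\widehat u(k)$.

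The second one, $\PP\supset\PP_0$, is the closure of the \emph{admissible} Hamiltonians. We call $P$ admissible if for some $\rho>0$ it extends holomorphically to the $\rho$-neighborhood of $\WW$ in $H^0_{c,0}$, and if on this neighborhood
$$
\|X_P(u)\|_{L^2}\le C\,,\qquad \|X_P(\tau_yu)-\tau_yX_P(u)\|_{L^2}\le C|y|\,.
$$

If $\|P\|_\WW$ is small and $E\in[E_1,E_2]$, the energy surface
$$
\Sigma_E(P):=\{u\in\OO:\ \HH(u)+P(u)=E\}
$$
is homeomorphic to the unit sphere of a Hilbert space, and \eqref{BO} defines a global flow on it (Section \ref{setup}). It always carries the norm topology of $H^{1/2}$. Our main result is the following.

\begin{theorem}\label{main}
Let $r>0$ and then $\e_0>0$ be small enough. Let $\XX$ be $\PP_0$, or $\PP$, or any closed affine subspace of $\PP$ with $\XX+\PP_0=\XX$. There is a residual subset of $\{P\in\XX:\|P\|_\WW<\e_0\}$ whose elements $P$ have the following property.

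For every $E\in[E_1,E_2]$ and for a residual set of initial data in $\Sigma_E(P)$, the forward orbit and the backward orbit under \eqref{BO} are both dense in $\Sigma_E(P)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $P$ be as in Theorem \ref{main} and $E\in[E_1,E_2]$.\\
(i) Every continuous first integral is constant on $\Sigma_E(P)$.\\
(ii) No nonempty compact invariant subset of $\Sigma_E(P)$ is Lyapunov stable. This applies to periodic orbits and to invariant tori of any dimension.\\
(iii) A generic solution on $\Sigma_E(P)$ satisfies
$$
\liminf_{t\to\infty}\|u(t)\|_{L^2}=0\,,\qquad \liminf_{t\to\infty}\|u(t)-u(0)\|=0\,.
$$
Thus all of its energy goes to arbitrarily high frequencies, and comes back, infinitely often.
\end{corollary}

Our second result concerns Poincar\'e's conjecture.

\begin{theorem}\label{periodic}
For a residual set of $P$ in $\{P\in\PP:\|P\|_\WW<\e_0\}$, the initial data of time periodic solutions of \eqref{BO} are dense in $\bigcup_{E_1\le E\le E_2}\Sigma_E(P)$.
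\end{theorem}

\begin{remark}
(i) The space $\PP_0$ contains the usual regularizing perturbations. Examples are a smooth stationary force, the rotation term $\partial_x^{-1}u$, and $\int F(x,\partial_x^{-1}u)\,dx$ with $F$ smooth in $x$ and entire in its second argument. By Theorem \ref{main}, each of them, if small, is a norm limit of quasi-ergodic perturbations.\\
(ii) The theorems are statements of Baire category in spaces of nonlocal Hamiltonians with bounded vector field. They do not decide the question for any one prescribed $P$, and they do not cover local densities $\int F(x,u)\,dx$, whose vector fields are unbounded. We claim no regularity beyond $H^{1/2}$ for the dense orbits.
\end{remark}

\medskip
\noindent{\em Outline of the proof of Theorem \ref{main}:}
One has to join two given open subsets of an energy surface by a small change of $P$. In Section \ref{decoupling} we change $P$ slightly so that the first $N$ Birkhoff modes form a closed system, while the other modes only rotate. By Poincar\'e recurrence, any two points of an energy surface of this system are joined by a pseudo-orbit with jumps of size $\e$ and length $O(\e^{-2N})$. Such a pseudo-orbit passes close to itself many times, so a perturbation which closes one jump disturbs the others. This is the usual obstacle to closing lemmas in high regularity.

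We remove it by giving a small total energy to a large set of high modes, whose frequencies we detune slightly and at random. These modes form a clock: their states at well separated times are almost orthogonal (Section \ref{clocks}). If $e_j$ are almost orthogonal unit vectors, then $\sum_j|e_j\cdot z|^p$ is at most $e^{Cp}$ on a complex ball, and $C$ does not depend on the exponential rate at which the number of vectors grows with $p$. The functions $(e_j\cdot z)^p$ therefore serve as analytic cutoffs, one for each jump. Taking $\e$ much smaller than $e^{-Cp}$, we close all the jumps at once (Section \ref{connecting}). Finally, one more high mode stores a variable amount of energy, which allows us to treat every energy surface (Section \ref{proofs}).

\medskip
\noindent{\em Related work:}
We rely on the Birkhoff coordinates of \cite{GK} and on their analyticity, proved by G\'erard, Kappeler and Topalov \cite{GKT}. On the stable side of the perturbation theory, Bambusi and G\'erard \cite{BG} proved exponentially long stability of the actions near finite gap tori, and Huang \cite{Hu} constructed infinite dimensional invariant tori for generalized BO equations. Results of this kind are compatible with ours, since they concern finite times or meagre sets of data.

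On the unstable side, growth of Sobolev norms for Hamiltonian PDEs was obtained by Bourgain \cite{Bo}, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, Hani \cite{Ha}, G\'erard and Grellier \cite{GG}, and recently by Chen \cite{Ch} for the cubic Schr\"odinger equation on $\T^2$. These works treat specific equations and produce large or unbounded norms. We know of no earlier result giving orbits dense in an energy surface for a nearly integrable Hamiltonian PDE.

In finite dimensions, generic density of periodic orbits and generic transitivity are known in the $C^1$ topology of vector fields or maps, by Pugh and Robinson \cite{PR}, Bonatti and Crovisier \cite{BC}, and Arnaud, Bonatti and Crovisier \cite{ABC}. From \cite{BC} we take the scheme of deducing transitivity from recurrence and a connecting lemma for pseudo-orbits. The use of Baire category in this subject goes back to Oxtoby and Ulam \cite{OU}. In high regularity, KAM tori exclude quasi-ergodicity near nondegenerate integrable systems with two degrees of freedom. The smooth closing lemma fails in general (Herman \cite{He1}), although it holds for three dimensional Reeb flows (Irie \cite{Ir}). Herman \cite{He2} asked for even one smooth nearly integrable example with a dense orbit on an energy surface; see \cite{KZZ} for a partial answer, and \cite{AD} for recent work on Arnold diffusion in the analytic category. Our argument needs infinitely many degrees of freedom and says nothing on these finite dimensional problems. That holomorphic functions on a Hilbert space can separate an orthonormal sequence is classical \cite{Di}.

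\medskip
\noindent{\em Notation:}
We write $h^s$ for the real Hilbert space of complex sequences $(\zeta_n)_{n\ge1}$ with $\sum n^{2s}|\zeta_n|^2<\infty$. In its complexification $h^s_c$, the variables $\zeta_n$ and $\overline\zeta_n$ are independent. The symbol $\|\cdot\|$ stands for the norm of $H^{1/2}$ or $h^1$, and for the associated dual and operator norms. The weaker norm of $L^2$ or $h^{1/2}$ is denoted by $|\cdot|_w$. Translations act on sequences by $(\tau_y\zeta)_n=e^{iny}\zeta_n$, and $\pi_N$ is the projection onto the space $\C^N$ of the first $N$ coordinates. We set $A_n:=n^2+cn$ and $\gamma_n:=|\zeta_n|^2$.

\section{The equation in Birkhoff coordinates}\label{setup}

We use the following known results. The analyticity of $\Phi$ and $\Phi^{-1}$ is \cite[Theorem 1.1]{GKT}. The rest is in \cite[Theorem 1, Sections 2, 3 and 8]{GK}.

\begin{proposition}\label{Birkhoff}
There is a real analytic diffeomorphism $\Phi:H^0_{r,0}\to h^{1/2}$, $u\mapsto(\zeta_n)_{n\ge1}$, which commutes with translations and satisfies $\|u\|_{L^2}^2=2\sum n\gamma_n$. It is canonical, so that Hamiltonian vector fields take the form $X_F=(i\,\partial F/\partial\overline\zeta_n)_{n\ge1}$. For $u\in H^{1/2}_{r,0}$ and $s_n:=\sum_{k\ge n}\gamma_k$,
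\begin{equation}\label{Hformula}
\HH=\sum_nA_n\gamma_n-\sum_{n,k}\min(n,k)\gamma_n\gamma_k=\sum_n(2n-1+c-s_n)s_n\,.
\end{equation}
For $P=0$, the flow of \eqref{BO} is $\zeta_n\mapsto e^{it\,\partial\HH/\partial\gamma_n}\zeta_n$.
\end{proposition}

Let $\KK$ be a compact, translation invariant subset of $H^0_{c,0}$ or $h^{1/2}_c$, and let $\KK_\rho$ be its $\rho$-neighborhood for $|\cdot|_w$. A map $g$ with values in one of these two spaces is \emph{tame} near $\KK$ if it is holomorphic and bounded on some $\KK_\rho$, and satisfies there $|g(\tau_yv)-\tau_yg(v)|_w\le C|y|$. By Cauchy's estimates and Gronwall's lemma, compositions, Lie brackets and flows of tame maps are tame where they are defined, and so are pullbacks of tame vector fields by tame diffeomorphisms.

\begin{lemma}\label{tame}
If $g$ is tame on $\KK_\rho$, then for $k\ge0$ and $v\in\KK_{\rho/2}$,
$$
\|d^kg(v)[v_1,\dots,v_k]\|\le C_k(1+\|v\|)\prod_j|v_j|_w+C_k\sum_i\|v_i\|\prod_{j\ne i}|v_j|_w\,.
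$$
\end{lemma}
\begin{proof}
By Cauchy's estimates, $d^kg$ is bounded and Lipschitz on $\KK_{\rho/2}$ for the weak norms. The same estimates, applied to $g\circ\tau_y-\tau_yg$, give
$$
\big|\tau_y\,d^kg(v)[v_1,\dots,v_k]-d^kg(\tau_yv)[\tau_yv_1,\dots,\tau_yv_k]\big|_w\le C|y|\prod_j|v_j|_w\,.
$$
It remains to use that $\|v\|^2$ is comparable to $|v|_w^2+\int_{-1}^1|\tau_yv-v|_w^2\,y^{-2}dy$.
\end{proof}

Closed balls of $H^{1/2}_{r,0}$ and $h^1$ are compact for $|\cdot|_w$, and near them $\Phi$ and $\Phi^{-1}$ extend to tame biholomorphisms. By Lemma \ref{tame}, $\Phi$ is therefore a diffeomorphism from $H^{1/2}_{r,0}$ onto $h^1$, and both $\Phi$ and $\Phi^{-1}$ preserve bounded sets. We fix $r$ so small that $\Phi$ is a tame biholomorphism near $\overline\WW$, and from now on
$$
\KK:=\Phi(\overline\WW)\,.
$$
This set is bounded in $h^1_c$. We use the same letters for objects expressed in $u$ and in $\zeta$. In the variables $\zeta$, a Hamiltonian $P$ is admissible if and only if $X_P$ is tame near $\KK$. Moreover $\|P\|_\WW$ is equivalent to the supremum of $\|X_P(\zeta)\|$ over $\Phi(\WW)$, which is finite for admissible $P$.

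Let $b:=(1+c)/2$. If $s_1\le b$, then \eqref{Hformula} gives
$$
\HH\ge\tfrac12\|\zeta\|^2,\qquad \HH\ge(2b-s_1)s_1,\qquad d\HH(\zeta)\zeta\ge2(1-s_1/b)\|\zeta\|^2 .
$$
As $E_3<b^2$, it follows that $\OO=\{s_1<b,\ \HH<E_3\}$. This set is bounded and star-shaped, and $\sup_\OO s_1<b$. Set $J:=[E_1/2,(E_2+E_3)/2]$. There is then $\e_*>0$ with the following property. Suppose that $G$ is \emph{near $\HH$}, meaning that
$$
\sup_\OO\big(|G-\HH|+\|dG-d\HH\|\big)<\e_*\,.
$$
Then for $E\in J$, every ray from $0$ meets $\{\zeta\in\OO:G=E\}$ exactly once, and on this surface
\begin{equation}\label{radial}
dG(\zeta)\zeta\,,\quad\|\zeta\|\,,\quad{\rm dist}(\zeta,\partial\OO)\quad\text{are bounded below by a positive constant.}
\end{equation}
Hence $\zeta\mapsto[\zeta]:=\zeta/\|\zeta\|$ maps the surface homeomorphically onto the unit sphere $\mathbb S$ of $h^1$. Its intersection with $\C^N$ is a sphere of dimension $2N-1$. We choose $\e_0$ so that $\HH+P$ is near $\HH$ whenever $\|P\|_\WW<\e_0$.

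For such $P\in\PP$, equation \eqref{BO} becomes
\begin{equation}\label{semilinear}
\dot\zeta_n=iA_n\zeta_n+Y_n(\zeta)\,,
\end{equation}
where $Y$ is holomorphic and bounded, with values in $h^1_c$, on a uniform $h^1_c$-neighborhood of $\OO$. The linear part generates isometries. So Duhamel's formula gives a local flow, whose time $t$ map is smooth and depends continuously on $P$, together with its differential.

Solutions are continuous in $h^1$ and $C^1$ in $h^{-1}$. Since $dP(\zeta)$ extends to $h^{-1}$, one may differentiate $P(\zeta(t))$, and one may differentiate $\HH$ after removing the linear rotation. This shows that $\HH+P$ is conserved. By \eqref{radial}, the flow is global for energies in $J$. Over a time $\delta$, it differs from the BO flow by $\delta X_P+o(\delta)$ in $h^1$, so $u=\Phi^{-1}(\zeta)$ solves \eqref{BO} in the sense of distributions. This is the flow meant in Section \ref{Introduction}.

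\begin{lemma}\label{Fourier}
Let $P,Z\in\PP$ with $\|P\|_\WW+\|Z\|_\WW<\e_0$. There are $Z_k\in\PP_0$ with $\|Z_k\|_\WW\le\|Z\|_\WW$ such that $Z_k\to Z$ pointwise on $\OO$, and such that the flows of $\HH+P+Z_k$ converge to the flow of $\HH+P+Z$. The convergence is uniform for bounded times and for compact sets of data with energies in the interior of $J$.
\end{lemma}
\begin{proof}
Let $\Pi_k$ be the projection onto the Fourier modes $|n|\le k$ of $u$, and set $Z_k(u):=Z((1-1/k)\Pi_ku)$. Since $\Pi_k\WW\subset\WW$, we have $\|Z_k\|_\WW\le\|Z\|_\WW$. The function $Z_k$ is holomorphic near the finite dimensional compact convex set $\Pi_k\overline\WW$. By the Oka--Weil theorem it is a $C^1$ limit of polynomials on this set, and these may be taken real for real $u$. Hence $Z_k\in\PP_0$.

The fields $X_{Z_k}$ are uniformly Lipschitz on $\OO$ and converge pointwise to $X_Z$, hence uniformly on compact sets. Now apply Gronwall's lemma to \eqref{semilinear}.
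\end{proof}

\section{Decoupling of the high modes}\label{decoupling}

We say that a Hamiltonian $K$ is \emph{decoupled} if
\begin{equation}\label{K}
K(\zeta)=\HH(\zeta)+f(\xi)+\sum_{n>N}d_n(\xi)|\zeta_n|^2\,,\qquad\xi:=\pi_N\zeta\,,
\end{equation}
where $f$ and the $d_n$ are real analytic, holomorphic near $\pi_N\KK$, and the sequence $(d_n)$ contains only finitely many different functions.

\begin{proposition}\label{reduction}
Let $P\in\PP$, $\eta>0$ and $N_0\ge1$. There are an admissible $P'$, a decoupled $K$ with $N\ge N_0$, and a real symplectic tame map $\Psi$, such that
$$
\|P'-P\|_\WW<\eta\,,\qquad \HH+P'=K\circ\Psi\,.
$$
The map $\Psi$ fixes $0$, conjugates the two flows, and is $\eta$-close to the identity in $C^1$ on a uniform $h^1_c$-neighborhood of $\KK$. The function $K$ is $\eta$-close to $\HH+P$ in $C^1(\OO)$.
\end{proposition}
\begin{proof}
By the definition of $\PP$ we may assume that $X:=X_P$ is tame on some $\KK_\rho$. Each of the four steps below changes $P$ by an arbitrarily small amount.

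\emph{Step 1: Taylor expansion.} Write $\zeta=x+v$ with $x=\pi_M\zeta$. On $\KK$ we have $\|v\|\le C$ and $|v|_w\le CM^{-1/2}$. For large $M$ let
$$
P_1(\zeta):=P(x)+dP(x)v+\tfrac12d^2P(x)[v,v]\,.
$$
Its vector field is
$$
X_{P_1}(\zeta)=X(x)+dX(x)v+\tfrac12\pi_M\,d^2X(x)[v,v]\,.
$$
By Taylor's formula and Lemma \ref{tame} with $k=2$, we get $\|P-P_1\|_\WW\le CM^{-1/2}$. Fix $M$. The variable $x$ may range over $\mathcal U:=\KK_{\rho/2}\cap{\rm Ran}\,\pi_M$, and $\pi_M\KK_{\rho/4}$ is relatively compact in $\mathcal U$.

\emph{Step 2: reduction to a band.} Let $R_y(x+v):=x+\tau_yv$. We claim that
\begin{equation}\label{cont}
\|P_1\circ R_y-P_1\|_\WW\to0\qquad\text{as }y\to0\,.
\end{equation}
The vector field of $P_1\circ R_y$ is $R_{-y}X_{P_1}\circ R_y$. Its first $M$ components converge, because they are Lipschitz in $v$ for $|\cdot|_w$, and $|\tau_yv-v|_w\le C|y|^{1/2}\|v\|$. The term $X(x)$ ranges over a compact subset of $h^1_c$, on which $\tau_y\to{\rm Id}$ uniformly.

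There remains the operator $B:=dX(x)$. Since $|\tau_yx-x|_w\le CM|y|$, tameness shows that $\tau_{-y}B\tau_y-B$ has norm $O(|y|)$ on $h^{1/2}$. Taking difference quotients, we see that $B$ is bounded on $h^{3/2}$. By interpolation, $\tau_{-y}B\tau_y-B$ has norm $O(|y|^{1/2})$ on $h^1$. This proves \eqref{cont}.

Let $P_2$ be the average of $P_1\circ R_y$ against the Fej\'er kernel of large order $m$. By \eqref{cont} it is close to $P_1$. It is the sum of a function of finitely many coordinates and of
\begin{equation}\label{band}
\sum_{n>M}d_n(x)|\zeta_n|^2+\sum_{\substack{n,k>M\\0<|n-k|\le m}}a_{nk}(x)\,\zeta_n\overline\zeta_k\,.
\end{equation}
Up to bounded factors, the coefficients are matrix entries of $B$ near the diagonal. So they are holomorphic and uniformly bounded on $\mathcal U$. Every expression \eqref{band} with such coefficients has a tame vector field on $\KK_{\rho/4}$. With $M$ and $m$ fixed, this field is bounded, in both norms and on bounded sets, by a constant times the supremum of the coefficients.

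\emph{Step 3: the diagonal.} By Montel's theorem, $\{d_n\}$ is relatively compact for locally uniform convergence on $\mathcal U$. We replace each $d_n$ by a nearby element of a finite subfamily, and still call the result $P_2$.

\emph{Step 4: removal of the band.} Let $S$ be the part of the second sum in \eqref{band} with $\max(n,k)>N$. For large $N$, the Hamiltonian $K:=\HH+P_2-S$ is decoupled. Also $S=O(N^{-2})$ in $C^1(\OO)$, so $K$ is close to $\HH+P$ in $C^1(\OO)$.

Let $\HH_2:=\sum A_n\gamma_n$ and $\{\chi,F\}:=dF\,X_\chi$. Define $\chi$ by replacing each coefficient $a_{nk}$ of $S$ by $ia_{nk}/(A_n-A_k)$. Then $\chi$ is real and $\{\chi,\HH_2\}=S$. Since $|A_n-A_k|\ge N$, we have $X_\chi=O(1/N)$ in both norms. Let $\Psi^t$ be the flow of $\chi$ and $\Psi:=\Psi^1$. Then
$$
K\circ\Psi=\HH+P_2+\int_0^1\Big(S\circ\Psi^t-S+\{\chi,K-\HH_2\}\circ\Psi^t\Big)dt\,.
$$
The fields of $S$ and $K-\HH_2$ are tame, with bounds independent of $N$; for the quartic part of $\HH$ this is read off from \eqref{Hformula}. Hence the integral is admissible, and by Cauchy's estimates its norm is $O(1/N)$. We set $P':=K\circ\Psi-\HH$ and take $N$ large.

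Because of the band structure of $\chi$, the differential $d\Psi(\zeta)$ extends to $h^{-1}$, continuously in $\zeta\in h^1$. The chain rule therefore applies along solutions, and the symplectic map $\Psi$ conjugates the flows.
\end{proof}

\section{Chains and clocks}\label{clocks}

The first lemma is the standard construction of pseudo-orbits for conservative maps, with a bound on their length.

\begin{lemma}\label{chain}
Let $\Sigma\subset\C^N$ be compact and connected. Let $g:\Sigma\to\Sigma$ be Lipschitz and preserve a finite measure of full support. For $a,a'\in\Sigma$ and $0<\e<1$, there are points $\xi_0,\dots,\xi_T=\xi_0$ of $\Sigma$, including $a$ and $a'$, with
$$
|g(\xi_j)-\xi_{j+1}|\le C\e\,,\qquad1\le T\le C\e^{-2N}.
$$
The constant depends only on $N$, the diameter of $\Sigma$ and the Lipschitz constant $\lambda$ of $g$.
\end{lemma}
\begin{proof}
Take an $\e$-dense subset of $\Sigma$ which contains $a,a'$ and has at most $C\e^{-2N}$ points. Draw an arrow from $q$ to $q'$ if $|g(q)-q'|\le(\lambda+3)\e$.

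Suppose that $|q-q'|\le2\e$. By Poincar\'e recurrence there are $x\in\Sigma$ and $k\ge1$ such that $x$ and $g^k(x)$ are within $\e$ of $q$. Approximating the intermediate iterates by points of the subset, we get a directed path from $q$ to $q'$. As $\Sigma$ is connected, any two points of the subset are thus joined by a directed path. Concatenate shortest nonempty paths from $a$ to $a'$ and back.
\end{proof}

The second lemma constructs the clock.

\begin{lemma}\label{clock}
Let $\delta,\alpha\in(0,1]$ and $B>0$. There is $\kappa>0$ such that the following holds for all large $L$. Let $\Lambda\subset[L,2L]$ be a set of at least $\delta L$ integers. Let $L\le T\le e^{B\sqrt L}$ and $\beta\in\R$, and let $\Omega_n$, $n\in\Lambda$, be real numbers with $|\Omega_n-A_n|\le1$. Then there are $\nu_n\in[0,\alpha]$ with
\begin{equation}\label{closeup}
(\Omega_n+\nu_n)T+\beta\in2\pi\Z\,,\qquad n\in\Lambda\,,
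\end{equation}
such that $\varphi(t):=(\#\Lambda)^{-1}\sum_{n\in\Lambda}e^{i(\Omega_n+\nu_n)t}$ satisfies
\begin{align}
|\varphi(t)|&\le\exp\big(-\kappa\min(1,L^2|t|)^2\big)&&\text{for }|t|\le T/2\,,\label{near}\\
|\varphi(t)|&\le2L^{-1/8}&&\text{for }L^{1/4}\le|t|\le T/2\,.\label{far}
\end{align}
By \eqref{closeup}, $|\varphi|$ is $T$-periodic.
\end{lemma}
\begin{proof}
\emph{Short times.} We show that \eqref{near} holds for $0<|t|\le t_0(\delta)$, for any choice of the $\nu_n$. Fix $q$ so large that every subset of $\{0,\dots,q-1\}^2$ of density at least $\delta/8$ contains the four vertices of a rectangle with sides parallel to the axes. Such a $q$ exists by the Cauchy--Schwarz inequality.

Let $\Lambda'\subset\Lambda$ contain at least half of $\Lambda$, and let $m$ be an integer with $1\le m\le L/q$. Averaging over $n_0\in[-L,2L]$, we find $n_0$ such that $n_0+(i+j)m\in\Lambda'$ for a set of pairs $(i,j)$ of density at least $\delta/8$. Hence $\Lambda'$ contains integers $n$, $n+k$, $n+l$, $n+k+l$ with $m\le k,l\le qm$. They satisfy
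$$
A_{n+k+l}-A_{n+k}-A_{n+l}+A_n=2kl\,.
$$
For $|t|\le1/(2q^2)$ take $m=\lfloor\min(L/q,(2q^2|t|)^{-1/2})\rfloor$. With $s:=\min(1,L^2|t|)$, this gives
$$
s/(4q^2)\le2kl|t|\le1\,.
$$
Replacing $A_n$ by $\Omega_n+\nu_n$ changes each phase by at most $2|t|$, which is less than $s/(100q^2)$ if $t_0$ is small and $L$ is large. So the phases $(\Omega_n+\nu_n)t$, $n\in\Lambda'$, cannot all lie within $s/(40q^2)$ of one point of the circle. Therefore at least half of the phases with $n\in\Lambda$ are at least this far from $\arg\varphi(t)$, and \eqref{near} follows.

\emph{Long times.} Let $\nu_n^0\in[0,2\pi/T)$ satisfy \eqref{closeup}, and let $k_0:=\lfloor\alpha T/2\pi\rfloor$. Choose the $\nu_n$ independently and uniformly in $\nu_n^0+\frac{2\pi}T\{0,\dots,k_0-1\}$. Then
$$
|\mathbb E\varphi(t)|\le\Delta(t):=\frac{|\sin(\pi k_0t/T)|}{k_0|\sin(\pi t/T)|}\,.
$$
For $|t|\le T/2$ we have $\Delta(t)\le C/(\alpha|t|)$. Moreover $\Delta(t)$ tends to $|\sin(\alpha t/2)/(\alpha t/2)|$ locally uniformly as $T\to\infty$. Hence $\Delta\le\theta<1$ for $t_0\le|t|\le T/2$, with $\theta$ independent of $L$.

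By Hoeffding's inequality, for each $t$ the probability that $|\varphi(t)-\mathbb E\varphi(t)|$ exceeds $L^{-1/8}/2$ is at most $4\exp(-\delta L^{3/4}/16)$. We apply this on a grid of mesh $L^{-3}$ in $[-T/2,T/2]$, which has $O(L^3e^{B\sqrt L})$ points. Since $|\varphi'|\le CL^2$, some choice of the $\nu_n$ gives $|\varphi|\le\Delta+L^{-1/8}$ on the whole interval. This yields \eqref{far} and the rest of \eqref{near}.
\end{proof}

The last lemma is a large values estimate of Hal\'asz--Montgomery type. We write $z\cdot z':={\rm Re}\sum z_n\overline{z_n'}$ for the real $\ell^2$ scalar product.

\begin{lemma}\label{sieve}
In the setting of Lemma \ref{clock}, let $T$ be an integer and $L=p^2$. Let $e_j$, $j\in\Z/T\Z$, be unit vectors of $\ell^2$ with $|e_i\cdot e_j|\le|\varphi(i-j)|$. If $L$ is large, then every unit vector $z$ satisfies
$$
\sum_j|e_j\cdot z|^p\le2L\,.
$$
\end{lemma}
\begin{proof}
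Let $\lambda:=2L^{-1/8}$. Suppose that $m$ indices, at mutual distances at least $L^{1/4}$, satisfy $|e_j\cdot z|\ge\sqrt{2\lambda}$. With suitable signs, \eqref{far} gives
$$
2\lambda m^2\le\Big\|\sum\pm e_j\Big\|_{\ell^2}^2\le m+\lambda m^2,
$$
so $m\le1/\lambda$. Hence at most $3L^{1/4}/\lambda\le L$ indices satisfy $|e_j\cdot z|\ge\sqrt{2\lambda}$. The others contribute at most $e^{Bp}(2\lambda)^{p/2}\le1$.
\end{proof}

\section{Connecting orbits}\label{connecting}

Let $G$ be near $\HH$, with flow $\Theta^t$. Let $x_0$ be a $T$-periodic point with energy in $J$ and with $X_G(x_0)\in h^1$. Choose an affine hyperplane $\Gamma$ through $x_0$, transversal to $X_G(x_0)$, and consider
\begin{equation}\label{F}
F:\Gamma\to h^1/\R x_0\,,\qquad F(x):=\Theta^T(x)-x\mod\R x_0\,.
\end{equation}
By \eqref{radial} and conservation of energy, the zeros of $F$ near $x_0$ are $T$-periodic points. We call the orbit \emph{nondegenerate} if $dF(x_0)$ is invertible. By the implicit function theorem, a nondegenerate orbit persists under perturbations of the Hamiltonian which are small in $C^0$ and change $\Theta^T$ little in $C^1$. The period $T$ is kept fixed here.

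The following connecting lemma is the core of the paper.

\begin{proposition}\label{connect}
Let $K$ be decoupled and near $\HH$. Let $a,a'\in\OO\cap\C^N$ satisfy $K(a)=K(a')=E$, with $E$ in the interior of $J$. Let $\eta,R_1>0$. There are a finite dimensional coordinate subspace $V\supset\C^N$ and a real Hamiltonian
$$
Q=Q_V+\sum_{n>N}\nu_n|\zeta_n|^2\,,
$$
with $(\nu_n)$ bounded, $Q_V$ an entire function of the coordinates in $V$ and $Q(0)=0$, such that:\\
(i) $\|X_Q\|\le\eta$ on the ball of radius $R_1$ in $h^1_c$;\\
(ii) $K+Q$ has a nondegenerate periodic orbit which lies in $V$ and passes within $\eta$ of $a$ and of $a'$.
\end{proposition}
\begin{proof}
We may assume that the ball of radius $R_1$ contains $\OO$. Fix $\alpha>0$ much smaller than $\eta/(1+R_1)$, and small enough that the Hamiltonians below are near $\HH$ and the energies below lie in $J$. A constant $A$ will be chosen in Step 2. Let $p$ be a large even integer and set
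$$
L:=p^2\,,\qquad\e:=e^{-Ap}\,.
$$
Constants may depend on $K$, $\alpha$ and $R_1$, but not on $p$. A quantity is called \emph{negligible} if it is $O(e^{-\kappa'p})$ for some $\kappa'>0$. This is unaffected by multiplication by powers of $L$.

\smallskip
\emph{Step 1: the pseudo-orbit.} Since the $d_n$ form a finite family, there is $\delta>0$, independent of $L$, and a set $\Lambda\subset[L,2L]$ of at least $\delta L$ integers on which $d_n$ equals a single function $d$. Let $V:=\C^N\times\C^\Lambda$, with points $(\xi,z)$. By \eqref{Hformula} and \eqref{K}, the space $V$ is invariant and
$$
K(\xi,z)=K(\xi,0)+\HH(0,z)+D(\xi)\,z\cdot z\,,\qquad D(\xi):=d(\xi)-2\sum_{k\le N}k|\xi_k|^2 .
$$
We consider states with $|z_n|^2=\mu^2/\#\Lambda$ for all $n\in\Lambda$, where $\mu:=\alpha/L$. They satisfy $\|z\|\le2\alpha$. For such states, $\xi$ follows the flow $g^t$ of $K_L:=K(\cdot,0)+\mu^2D$. The mode $z_n$ rotates with frequency $\Omega_n+D(\xi(t))$, where $\Omega_n=A_n+O(1/L)$ is constant.

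The surface $\{K_L=E\}\cap\OO\cap\C^N$ is a sphere, and $g^1$ preserves its Liouville measure. The rays through $a$ and $a'$ meet it at points which tend to $a$ and $a'$ as $L\to\infty$. Lemma \ref{chain} gives a closed chain $(\xi_j)$ through these two points, with jumps $O(\e^2)$. Repeating it $L$ times, we obtain a length $T$ with $L\le T\le e^{5NAp}$. Set
$$
\beta_j:=\sum_{0\le i<j}\int_0^1D(g^t\xi_i)\,dt\,,
$$
and choose $\nu_n$, $n\in\Lambda$, by Lemma \ref{clock} with $\beta=\beta_T$. Let $G:=K+\sum_{n\in\Lambda}\nu_n|z_n|^2$, and let $\Theta^t$ be its flow on $V$. Define
$$
x_j:=(\xi_j,z_j)\,,\qquad (z_j)_n:=\frac\mu{\sqrt{\#\Lambda}}\,e^{i(\Omega_n+\nu_n)j+i\beta_j}\,,\qquad y_j:=\Theta^{1/2}x_j\,.
$$
By \eqref{closeup}, $x_T=x_0$, so we take indices modulo $T$. All the $x_j$ have the same energy $E':=G(x_j)$, and
\begin{equation}\label{jump}
\|\Theta^1x_j-x_{j+1}\|\le C\e^2 .
\end{equation}
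The flow is of the form \eqref{semilinear}, with $A_n\le CL^2$ on $V$. Hence for $|t|\le1$ the first two differentials of $\Theta^t$ are bounded. With $s:=L^2|t|$, we also have
\begin{equation}\label{short}
\|d\Theta^t(y_j)-{\rm Id}\|+\|\Theta^ty_j-y_j\|\le Cs\,,\qquad\|\Theta^ty_j-y_j-tX_G(y_j)\|\le Cs^2 .
\end{equation}

\smallskip
\emph{Step 2: analytic cutoffs.} Write $\hat z:=z/\mu$, and let $e_j$ be the value of $\hat z$ at $y_j$. It is a unit vector of $\ell^2$. Extending the scalar product bilinearly, define the entire functions
$$
w_j(z):=(e_j\cdot\hat z)^p\exp\Big(\frac p2(1-\hat z\cdot\hat z)\Big)\,.
$$
Let $\mathcal B_j$ be the set of real linear forms $\ell_j$ on $V$ with
$$
\ell_j(X_G(y_j))=0\,,\qquad\|\ell_j\|\le\e\,.
$$
For $\ell=(\ell_j)\in\mathcal B:=\prod_j\mathcal B_j$, set
$$
q_j(\zeta):=w_j(z)\,\ell_j(\zeta-y_j)\,,\qquad Q_\ell:=\sum_{j\in\Z/T\Z}q_j\,.
$$

On the complex ball of radius $R_1+2$, the $\ell^2$ norm of $\hat z$ is at most $(R_1+2)/\alpha$. Apply Lemma \ref{sieve} to the real and imaginary parts of $\hat z$, and then use Cauchy's estimates. Passing from $dQ_\ell$ to $X_{Q_\ell}$ costs a factor $O(L^2)$. We obtain, on the complex ball of radius $R_1$ and for large $p$,
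\begin{equation}\label{global}
|Q_\ell|+\|X_{Q_\ell}\|+\|dX_{Q_\ell}\|\le e^{C_1p}\e\,,
\end{equation}
where $C_1>0$ depends only on $R_1$ and $\alpha$. In particular \emph{$C_1$ does not depend on $A$}. We fix $A:=3C_1$. Then the right side of \eqref{global} is negligible, and its square is a negligible multiple of $\e$.

Next we estimate $w_j$ along the pseudo-orbit, where $\hat z\cdot\hat z=1$. With $\sigma:=e_j\cdot\hat z$, we have there $w_j=\sigma^p$, and the gradient of $w_j$ in $\hat z$ is $p\sigma^{p-1}(e_j-\sigma\hat z)$. Thus
\begin{equation}\label{dw}
\|dw_j\|\le Cp\,|\sigma|^{p-1}\|\hat z-e_j\|_{\ell^2}\,.
\end{equation}
At the point $\Theta^ty_i$ with $|t|\le1/2$, one has $|\sigma|\le|\varphi(t+i-j)|$. By \eqref{near} and \eqref{far}, at such a point
\begin{equation}\label{cross}
\sum_{j\ne i}\big(|w_j|+\|dw_j\|\big)\le Cp\Big(L^{1/4}e^{-\kappa(p-1)}+T(2L^{-1/8})^{p-1}\Big)\,,
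\end{equation}
which is negligible. The term $j=i$ is also negligible when $t=\pm1/2$.

\smallskip
\emph{Step 3: the effect of one term.} Let
$$
\overline q_j:=\int_{-1/2}^{1/2}q_j\circ\Theta^t\,dt\,,\qquad m_j:=\int_{-1/2}^{1/2}w_j(\Theta^ty_j)\,dt\,.
$$
The last integrand is nonnegative because $p$ is even. By \eqref{short}, $\sigma\ge1-Cs^2$ at $\Theta^ty_j$. Hence $m_j\ge C^{-1}L^{-2}p^{-1/2}$. For $v\in V$,
$$
d\overline q_j(y_j)v=\int_{-1/2}^{1/2}\Big(w_j\,\ell_j(d\Theta^tv)+\ell_j(\Theta^ty_j-y_j)\,dw_j(d\Theta^tv)\Big)dt\,,
$$
where $w_j$ and $dw_j$ are evaluated at $\Theta^ty_j$. Since $\ell_j(X_G(y_j))=0$, \eqref{short} gives $|\ell_j(\Theta^ty_j-y_j)|\le C\e s^2$. Using also \eqref{near} and \eqref{dw}, we get
\begin{equation}\label{kick}
\|d\overline q_j(y_j)-m_j\ell_j\|\le\frac{C\e}{L^2}\int_0^{L^2}(s+ps^3)\,e^{-\kappa(p-1)\min(1,s)^2}ds\le Cp^{-1/2}m_j\e\,.
\end{equation}
Furthermore, $d\overline q_j(y_j)X_G(y_j)=q_j(\Theta^{1/2}y_j)-q_j(\Theta^{-1/2}y_j)$ is a negligible multiple of $\e$.

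\smallskip
\emph{Step 4: closing all the jumps.} Let $\Theta_\ell^t$ be the flow of $G+Q_\ell$. Let $\tilde x_j$ be the point of the ray through $x_j$ at which $G+Q_\ell=E'$. It depends continuously on $\ell$. By \eqref{radial} and \eqref{cross}, $\|\tilde x_j-x_j\|$ is a negligible multiple of $\e$. Consider
$$
v_j(\ell):=\Theta^{-1/2}\Theta^1_\ell\tilde x_j-\Theta^{-1/2}\tilde x_{j+1}\,.
$$
For $|t|\le1/2$, the curve $t\mapsto\Theta^{-t}\Theta_\ell^{t+1/2}\tilde x_j$ is an integral curve of the time dependent field $X_{Q_\ell\circ\Theta^t}$. By \eqref{global}, its displacement equals $\int X_{Q_\ell\circ\Theta^t}(y_j)\,dt$ up to a negligible multiple of $\e$. Together with \eqref{jump} and \eqref{cross}, this shows that
\begin{equation}\label{vj}
v_j(\ell)-X_{\overline q_j}(y_j)\quad\text{is a negligible multiple of }\e\,,
\end{equation}
uniformly in $j$ and $\ell$.

Let $v\mapsto v^\flat$ be the isomorphism from $V$ to its dual which sends $X_F$ to $dF$. Let $\Pi_j$ be the projection of the dual onto the annihilator of $X_G(y_j)$, along $y_j^\flat$. It is well defined because $|y_j^\flat(X_G(y_j))|=|dG(y_j)y_j|$ is bounded below. The norms of both maps are bounded by powers of $L$. By Step 3 and \eqref{vj},
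$$
\big\|\ell_j-m_j^{-1}\Pi_jv_j(\ell)^\flat\big\|\le Cp^{-1/2}\e\,.
$$
For large $p$, the continuous map $\ell\mapsto(\ell_j-m_j^{-1}\Pi_jv_j(\ell)^\flat)_j$ therefore sends the compact convex set $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $\ell$.

For this $\ell$, each $v_j(\ell)$ is a multiple of $y_j$. It is the difference of two points close to $y_j$ at which the function
$$
(G+Q_\ell)\circ\Theta^{1/2}=G+Q_\ell\circ\Theta^{1/2}
$$
takes the same value $E'$. By \eqref{radial} and \eqref{global}, this function is strictly increasing in the direction $y_j$ near $y_j$. Hence $v_j(\ell)=0$, that is,
$$
\Theta_\ell^1\tilde x_j=\tilde x_{j+1}\qquad\text{for all }j\in\Z/T\Z\,.
$$
We have found a $T$-periodic orbit of $G+Q_\ell$ in $V$. It stays within a negligible distance of the pseudo-orbit, so it passes within $3\alpha$ of $a$ and $a'$.

Its minimal period is $T$. Otherwise it would have a period $t\in[T/4,T/2]$, and $|\varphi(t)|$ would be close to $1$, contrary to \eqref{far}.

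\smallskip
\emph{Step 5: nondegeneracy.} From now on $p$ is fixed. We rename $G+Q_\ell$, its flow and $\tilde x_0$ as $G$, $\Theta^t$ and $x_0$. We first work in $V$, by a standard transversality argument. Let $\omega$ be the symplectic form, $\mathcal M:=d\Theta^T(x_0)$ and $\mathcal N:=\ker(\mathcal M-{\rm Id})$.

The range of $\mathcal M-{\rm Id}$ is the $\omega$-orthogonal space of $\mathcal N$, and it is contained in $\ker dG(x_0)\simeq V/\R x_0$. Hence, for the map \eqref{F} restricted to $V$, the kernel of $dF(x_0)$ is isomorphic to $\mathcal N/\R X_G(x_0)$. The form $\omega$ identifies the cokernel with the dual of this space.

Adding $\lambda Z$ to $G$ changes $\Theta^T$ by $\lambda\,d\Theta^TX_{\overline Z}+O(\lambda^2)$, where $\overline Z:=\int_0^TZ\circ\Theta^tdt$. Take $Z$ smooth and supported in a small flow box around $\Theta^{T/2}x_0$. Since the period is minimal, the germ of $\overline Z$ at $x_0$ can be any function which is constant along the flow lines. Polynomials are dense in $C^2$ on compact sets, and $2$-jets at $x_0$ form a finite dimensional space. So each $2$-jet of $\overline Z$ obtained in this way is also obtained from a polynomial $Z$. This has two consequences.

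First, the differential of $F(x_0)$ with respect to polynomial perturbations is onto $V/\R x_0$. Second, there is a polynomial $Z_*$ with $d\overline Z_*(x_0)=0$ whose Hessian $d^2\overline Z_*(x_0)$ is nonnegative with kernel $\R X_G(x_0)$. The implicit function theorem, in a finite dimensional space of polynomials, gives a curve $Z_\lambda=\lambda Z_*+O(\lambda^2)$ along which $F(x_0)$ stays zero.

The derivative of $dF(x_0)$ along this curve induces a map from the kernel to the cokernel. With the identifications above, this map is the positive definite form $d^2\overline Z_*(x_0)$ on $\mathcal N/\R X_G(x_0)$, up to a nonzero constant. It is therefore bijective, and $dF(x_0)$ is invertible on $V$ for small $\lambda\ne0$. We set $Q_V:=Q_\ell+Z_\lambda-Z_\lambda(0)$ with $\lambda$ very small.

Finally consider the modes $n>N$ with $n\notin\Lambda$. The linearized flow along the orbit preserves $V$ and rotates each of these modes separately. We choose $\nu_n\in[0,2\pi/T]$ so that the total angle of rotation is $\pi$ modulo $2\pi$. This does not change the flow on $V$, and $d\Theta^T(x_0)=-{\rm Id}$ on the complement of $V$. So the orbit is nondegenerate in $h^1$, which proves (ii). Property (i) follows from \eqref{global} and $0\le\nu_n\le\alpha$.
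\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{periodic}}\label{proofs}

We first combine Propositions \ref{reduction} and \ref{connect}. Let $P\in\PP$ with $\|P\|_\WW<\e_0$. Let $v,v'\in\mathbb S$ have finite support, let $E$ be in the interior of $J$, and let $\eta>0$ be small. Take $P'$, $K$ and $\Psi$ from Proposition \ref{reduction}, with $v,v'\in\C^N$. Let $a,a'$ be the points of $\{K=E\}\cap\OO$ on the rays through $v,v'$. Take $Q$ from Proposition \ref{connect}, with $R_1$ so large that the ball of radius $R_1-1$ contains $\Psi(\KK)$.

The field $X_Q$ is tame, so $P'':=P'+Q\circ\Psi$ is admissible, and
\begin{equation}\label{final}
\|P''-P\|_\WW\le C\eta\,,\qquad\HH+P''=(K+Q)\circ\Psi\,.
\end{equation}
The Hamiltonian $K+Q$ has a nondegenerate periodic orbit in $V$, with energy $E+O(\eta)$, which passes within $\eta$ of $a$ and $a'$.

\medskip
\noindent{\em Proof of Theorem \ref{main}.}
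Let $U,U'\subset\mathbb S$ be open and nonempty. We say that $P$ \emph{links} $U$ to $U'$ at energy $E$ if some solution on $\Sigma_E(P)$ satisfies $[\zeta(0)]\in U$ and $[\zeta(t)]\in U'$ for some $t>0$. This is an open condition on $(P,E)$. So for each compact interval $I\subset[E_1,E_2]$, the set $\mathcal G(U,U',I)$ of those $P\in\XX$ with $\|P\|_\WW<\e_0$ which link $U$ to $U'$ at all energies in $I$ is open. We show that it is dense.

Pick $v\in U$ and $v'\in U'$ with finite support. By \eqref{radial} there is $\delta>0$, independent of $P$ and $E$, with the following property. If $a$ is a point of one of our energy surfaces on the ray through $v$, then $[\zeta]\in U$ whenever $\|\zeta-a\|\le3\sqrt\delta$, and likewise for $v'$ and $U'$. We also require that $[E_1-4\delta,E_2+4\delta]$ lie in the interior of $J$. A finite intersection of open dense sets is dense. So it suffices to treat an interval $I\subset[E-\delta,E+\delta]$ with $E\in[E_1,E_2]$.

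Given $P$, perform the construction above at energy $E-2\delta$, with $\eta$ much smaller than $\delta$. It gives a solution $x(t)\in V$ of $K+Q$ and a time $t_1>0$ with $\|x(0)-a\|\le\eta$ and $\|x(t_1)-a'\|\le\eta$.

Let $n$ be larger than all the indices of $V$. For $0\le\sigma\le4\delta$, let $\zeta^\sigma(t)$ be the solution of $K+Q$ whose initial datum is $x(0)$, except that $\zeta_n(0)=\sqrt\sigma/n$. By \eqref{K} and the form of $Q$, the action $|\zeta_n|^2=\sigma/n^2$ is constant, and the other modes outside $V$ remain zero. The mode $n$ changes the vector field on $V$ by $O(n^{-2})$. Hence, as $n\to\infty$ and uniformly in $\sigma$, the $V$-component of $\zeta^\sigma(t_1)$ tends to $x(t_1)$, and
$$
(K+Q)(\zeta^\sigma)=E-2\delta+\sigma+O(\eta)+o(1)\,.
$$
Fix $n$ large. By \eqref{final}, the curves $\Psi^{-1}\zeta^\sigma(t)$ form a compact family of solutions of $\HH+P''$. Their directions lie in $U$ at time $0$ and in $U'$ at time $t_1$. Their energy is less than $E-\delta$ for $\sigma=0$ and greater than $E+\delta$ for $\sigma=4\delta$.

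The Hamiltonian $P''$ need not belong to $\XX$. Apply Lemma \ref{Fourier} to $Z:=P''-P$. For large $k$, the solutions of $\HH+P+Z_k$ with the same initial data have the same properties. By the intermediate value theorem, their energies cover $I$. Thus $P+Z_k\in\mathcal G(U,U',I)$, and $\|Z_k\|_\WW\le C\eta$. This proves the density.

Now let $U,U'$ run through a countable base of $\mathbb S$. The intersection of the sets $\mathcal G(U,U',[E_1,E_2])$ is residual. Let $P$ belong to it and let $E\in[E_1,E_2]$. For each $U'$, the points of $\Sigma_E(P)$ whose forward orbit meets $\{[\zeta]\in U'\}$ form an open dense set. Exchanging the roles of $U$ and $U'$, we get the same for backward orbits. Since $\Sigma_E(P)$ is homeomorphic to the complete metric space $\mathbb S$, Baire's theorem concludes the proof.
\hfill$\square$

\medskip
\noindent{\em Proof of Corollary \ref{cor}.}
Item (i) is immediate. For (ii), note that every neighborhood of the compact set contains points with dense forward orbit, while $\Sigma_E(P)$ is not contained in small neighborhoods of a compact set.

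For (iii), a compact arc is nowhere dense in $\Sigma_E(P)$, so a dense forward orbit accumulates at every point as $t\to\infty$. It accumulates in particular at $u(0)$, and at the point of $\Sigma_E(P)$ on the positive $\zeta_n$-axis. By Proposition \ref{Birkhoff}, the $L^2$ norm of the latter point is $O(n^{-1/2})$.
\hfill$\square$

\medskip
\noindent{\em Proof of Theorem \ref{periodic}.}
Let $U\subset\mathbb S$ be open and nonempty, and let $I\subset[E_1,E_2]$ be an open interval. Given $P$, perform the construction above with $v=v'\in U$, $E\in I$ and $\eta$ small. Then $\HH+P''$ has a periodic point $\zeta$ with $[\zeta]\in U$ and energy in $I$, whose image under $\Psi$ is nondegenerate for $K+Q$.

The time $T$ map of the flow depends continuously on the perturbation in $C^1$, and so does its conjugate by the fixed map $\Psi$. Hence such a periodic point exists for all perturbations in a neighborhood of $P''$ in $\PP$. The set of perturbations with a periodic point of direction in $U$ and energy in $I$ thus contains an open dense set.

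Let $U$ and $I$ run through countable bases. The theorem follows, because direction and energy identify $\bigcup_{E_1\le E\le E_2}\Sigma_E(P)$ homeomorphically with $\mathbb S\times[E_1,E_2]$.
\hfill$\square$

\end{document}
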